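% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}

\topmatter
\title
The cyclotomic trace for nonconnective $S$-algebras
\endtitle
\abstract
We prove the Dundas--Goodwillie--McCarthy theorem for every bounded below
$S$-algebra over which smash products of connective modules are uniformly
bounded below.  This covers all weakly approximable stable categories, and
quotient stacks with arbitrary affine stabilizers in characteristic zero.
The proof shows that, up to a finite shift, such an $S$-algebra has the
same localizing invariants as a connective one.  The theorem fails for
general $(-2)$-connective $S$-algebras.
\endabstract
\endtopmatter

\define\Perf{\operatorname{Perf}}
\define\thk{\operatorname{thick}}
\define\cE{\Cal E}
\define\cI{\Cal I}
\define\cO{\Cal O}
\define\cT{\Cal T}
\define\cX{\Cal X}
\define\cY{\Cal Y}
\define\F{\Bbb F}
\define\Q{\Bbb Q}
\define\Z{\Bbb Z}

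\document

\head 1. Introduction \endhead

In this paper we extend the comparison between relative algebraic
$K$-theory and relative topological cyclic homology to a large class of
$S$-algebras with homotopy in negative degrees.  Let $A \to B$ be a map of
connective $S$-algebras that is surjective on $\pi_0$, with nilpotent
kernel.  The theorem of Dundas, Goodwillie and McCarthy
\cite{DGM13, 7.0.0.2} asserts that the square
$$
\CD
K(A) @>>> TC(A) \\
@VVV @VVV \\
K(B) @>>> TC(B)
\endCD
\tag 1.1
$$
is homotopy cartesian.  Here $K$ is nonconnective algebraic $K$-theory and
$TC$ is integral topological cyclic homology.  Land and Tamme \cite{LT19}
call a localizing invariant~$E$ {\it truncating\/} if $E(R) \simeq
E(\pi_0 R)$ for every connective~$R$.  They show that every such invariant
inverts the maps $A \to B$ above.  The fiber $K^{inv}$ of $K \to TC$ is the
main example.

Both $K$ and $TC$ are defined for all small stable $\infty$-categories, and
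the first derivative of $K$-theory is topological Hochschild homology in
that generality \cite{HNS24}.  Much less is known about~(1.1).  Elmanto
and Sosnilo \cite{ES22} treat categories with a bounded weight structure.
They deduce the theorem for quotients of affine schemes by linearly
reductive groups, and for stacks with affine diagonal and nice (in
particular, linearly reductive) stabilizers.  Levy \cite{Le22, Theorems~B
and~C} treats homotopy fixed points of $\Z$-actions on connective
$S$-algebras, and $(-1)$-connective $S$-algebras with finitely
generated~$\pi_{-1}$.  These results leave open the problem of finding a
form of the theorem for $S$-algebras that reach below degree~$-1$, and for
stacks such as the quotient of a projective scheme by an arbitrary linear
algebraic group.

Our aim is to solve this problem.  One might hope that it suffices for $A$
to be bounded below and for $A \to B$ to be very highly connected.  This is
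false already when $A$ is $(-2)$-connective, see Proposition~9.1.  What is
missing is control of smash products.  We say that $A$ is {\it tame of type
$(d,e)$\/} if $A$ is $(-d)$-connective and $M \wedge_A N$ is
$(-e)$-connective for all right and left $A$-modules $M$ and $N$ whose
underlying spectra are connective.  Our main result, proved as Theorem~5.2,
is the following.

\proclaim{Theorem 1.2}
Let $A$ be a tame $S$-algebra and let $A \to B$ be a nilpotent extension.
Then $E(A) \to E(B)$ is an equivalence for every truncating invariant~$E$.
In particular, the square~$(1.1)$ is homotopy cartesian.
\endproclaim

Nilpotent extensions are introduced in Definition~2.2.  For connective~$A$
they are the usual ones, and for $A$ of type $(d,e)$ they include all maps
with $(e+1)$-connective fiber.  The theorem follows from a structural
statement, given in relative form in Theorem~5.1.

\proclaim{Theorem 1.3}
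Let $A$ be tame of type $(d,e)$, with $w = d+e \ge 1$.  There is a
connective $S$-algebra~$R$ such that
$$
E(A) \simeq \Sigma^{-w} E(R)
$$
for every localizing invariant~$E$.
\endproclaim

We allow $S$-algebras with several objects, so that these theorems also
apply to categories without a single generator.  The scope of the
hypothesis is shown by the following list, which collects results from
Sections~6, 7 and~8.

\proclaim{Theorem 1.4}
Each of the following is the category of perfect modules over a tame
$S$-algebra.

(a) The compact objects in a presentable stable $\infty$-category that is
weakly approximable in the sense of Neeman.

(b) The idempotent completion of the bounded derived category of a small
exact category of finite homological dimension.

(c) The perfect complexes on $[Z/G]$, where $G$ is a reductive group over a
field of characteristic zero acting on a quasi-affine derived scheme~$Z$.

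(d) The perfect $R^{h\Z^n}$-modules, where $\Z^n$ acts on a connective
$S$-algebra~$R$, locally unipotently on homotopy groups.
\endproclaim

The stacks in~(c) include every quotient of a quasi-projective scheme by a
linearized action of a linear algebraic group, reductive or not.  For all
of them we find that truncating invariants are insensitive to nilpotent
thickenings and to derived structure, see Theorem~7.2.

The first step of the proof is the one used by Levy for
\cite{Le22, Theorem~C}.  We kill the negative homotopy groups of $A$ to get
a module with a connective endomorphism algebra~$\Lambda$, and form the
quotient $\Perf(L)$ of $\Perf(\Lambda)$ by $\Perf(A)$.  The module lies in
the heart of a compactly generated weight structure \cite{Bo10},
\cite{Pa12}.  Such weight structures were related to approximability in
\cite{BV20}.  As in the deloopings of \cite{Wag72} and \cite{Sc04}, an
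infinite sum makes the invariants of $\Lambda$ vanish.  In Levy's case $L$
is connective, but in general it is not.  The new observation is that $L$
is again tame, of type $(d+e-1,0)$, and that nilpotent extensions of $A$
induce nilpotent extensions of~$L$.  The construction can therefore be
repeated, and it terminates.

\medskip

Section~2 contains the definitions and the construction of the module.  In
Section~3 we study the resulting localization sequence, and in Section~4 we
follow a nilpotent extension through it.  The main theorems are deduced in
Section~5.  Sections~6, 7 and~8 treat the examples, and Section~9 shows
that tameness cannot be omitted.

\head 2. Tame $S$-algebras \endhead

We work in stable $\infty$-categories, so all smash products, function
spectra and colimits are derived.  An $S$-algebra is an associative ring
spectrum.  It may have a set of objects, in which case it is a small
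spectral category.  Maps of $S$-algebras are taken to be bijective on
objects.  A module is then a family of spectra indexed by the objects, and
by a free module we mean a representable one.  An algebra, module or
bimodule is {\it $n$-connective\/} if each of its underlying spectra has
$\pi_j = 0$ for $j<n$.

We write $\thk(X)$ for the thick subcategory generated by~$X$, and
$\Perf(A)$ for the thick subcategory generated by the free right
$A$-modules.  An object is {\it built from\/} a class of objects if it lies
in the closure of that class under sums, extensions, retracts and
sequential colimits.

A localizing invariant $E$ is a functor from small idempotent complete
stable $\infty$-categories to a stable $\infty$-category that takes exact
sequences to cofiber sequences.  As in \cite{LT19}, and in contrast to
\cite{BGT13}, it need not preserve filtered colimits.  We write $E(A)$ for
$E(\Perf(A))$.

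\definition{Definition 2.1}
A left $A$-module or an $A$-bimodule $N$ is {\it $n$-positive\/} if $M
\wedge_A N$ is $n$-connective for every connective right $A$-module~$M$.
It is {\it positive\/} if it is $0$-positive.  Let $d, e \ge 0$.  The
$S$-algebra $A$ is {\it tame of type $(d,e)$\/} if it is $(-d)$-connective
and every connective left $A$-module is $(-e)$-positive.
\enddefinition

A left module built from the $\Sigma^j P$, with $P$ free and $j \ge n$, is
$n$-positive.  If $A$ is connective, then a module is $n$-positive if and
only if it is $n$-connective.

\definition{Definition 2.2}
Let $f \: A \to B$ be a map of $S$-algebras, with fiber the
$A$-bimodule~$I$.  Let $I^r = I \wedge_A \dots \wedge_A I \to A$ be the
$r$-th smash power of the map $I \to A$.  We call $f$ a {\it nilpotent
extension\/} if $I$ is positive and, for some $r\ge1$, the bimodule map
$I^r \to A$ factors through a $1$-positive bimodule.
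\enddefinition

\proclaim{Lemma 2.3}
(a) Let $A$ be connective, with one object.  Then $f$ is a nilpotent
extension if and only if $B$ is connective and $\pi_0(f)$ is surjective
with nilpotent kernel.

(b) If $A$ is tame of type $(d,e)$ and $I$ is $(e+1)$-connective, then $f$
is a nilpotent extension.
\endproclaim

\demo{Proof}
In case~(a), $I$ is connective precisely when $B$ is connective and
$\pi_0(f)$ is surjective.  The image of $\pi_0(I^r)$ in $\pi_0(A)$ is then
the $r$-th power of the kernel.  This image is zero if and only if the
bimodule map $I^r \to A$ lifts to $\tau_{\ge1} A$, which happens if and
only if it factors through some $1$-connective bimodule.  In case~(b), $I$
is $1$-positive and we take $r=1$.
\qed
\enddemo

\proclaim{Lemma 2.4}
Let $A$ be $(-d)$-connective.  There is a right $A$-module $X$ such that

(a) $X$ is connective;

(b) $F_A(X, M)$ is connective for every connective right $A$-module~$M$;

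(c) $\Perf(A)$ is contained in $\thk(X)$;

(d) $X$ is equivalent to a countably infinite sum of copies of itself.
\endproclaim

\demo{Proof}
Call a module {\it low\/} if it has property~(b).  The modules $\Sigma^j P$
with $P$ free and $j\le0$ are low, and low modules are closed under sums
and extensions.  If the maps in a sequence $0 = Z_0 \to Z_1 \to \dots$ have
low cofibers, then its colimit is low.  Indeed, for connective~$M$ the
tower $\{F_A(Z_i, M)\}_i$ consists of connective spectra and maps with
connective fibers.  These maps are surjective on~$\pi_0$, so the limit is
connective by the Milnor sequence.

Let $Y$ be low and $(-k)$-connective, with $k\ge1$.  Put $Y_0 = Y$, and let
$Y_{i+1}$ be the cofiber of a map to $Y_i$ that is surjective on all
negative homotopy groups, from a sum of modules $\Sigma^j P$ with $P$ free
and $j<0$.  The colimit $Y_\infty$ is connective.  Each $Y_{i+1}/Y_i$ is
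low, hence so are $Y_\infty/Y$ and $Y_\infty$.  The cofiber sequence
$$
Y \to Y_\infty \to Y_\infty/Y
$$
shows that $Y_\infty/Y$ is $(1-k)$-connective.  By induction on~$k$, the
module $Y$ lies in the thick subcategory generated by finitely many
connective low modules.

Apply this to each free module, and let $X$ be the sum of countably
infinitely many copies of each of the connective low modules that occur.
\qed
\enddemo

\head 3. A localization sequence \endhead

Let $A$ be any $S$-algebra, and let $X$ be a right $A$-module with
properties~(c) and~(d) of Lemma~2.4.  Put
$$
\Lambda = F_A(X, X) \qquad\text{and}\qquad X^\vee = F_A(X, A) \,.
$$
Then $\Lambda$ is an $S$-algebra with one object, $X$ is a
$\Lambda$-$A$-bimodule, and $X^\vee$ is an $A$-$\Lambda$-bimodule.  By
Morita theory \cite{SS03}, the functor $F_A(X, -)$ identifies $\thk(X)$
with $\Perf(\Lambda)$.  Let $L$ be the endomorphism $S$-algebra of $X$ in
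the Verdier quotient $\thk(X)/\Perf(A)$.  We obtain an $S$-algebra map
$\Lambda \to L$ and an exact sequence
$$
\Perf(A) \to \Perf(\Lambda) \to \Perf(L) \,.
\tag 3.1
$$

\proclaim{Lemma 3.2}
(a) The multiplication $L \wedge_\Lambda L \to L$ is an equivalence, and
restriction identifies the right $L$-modules with the right
$\Lambda$-modules $N$ such that $N \wedge_\Lambda X \simeq 0$.  There is a
cofiber sequence
$$
X \wedge_A X^\vee \to \Lambda \to L \,.
$$

(b) The evaluation map $F_A(X, Y) \wedge_\Lambda X \to Y$ is an equivalence
for every right $A$-module~$Y$.

(c) The boundary map $E(L) \to \Sigma E(A)$ is an equivalence for every
localizing invariant~$E$.
\endproclaim

\demo{Proof}
The first functor in~(3.1) extends to the fully faithful functor $M \mapsto
M \wedge_A X^\vee$ on all modules.  For $P$ free, the perfect
$\Lambda$-module $F_A(X, P)$ has dual $F_A(P, X)$, so the right adjoint is
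$N \mapsto N \wedge_\Lambda X$.  By the localization theorem \cite{Ne92},
\cite{BGT13, \S5}, restriction along $\Lambda \to L$ is fully faithful,
with image the kernel of this right adjoint, and there are cofiber
sequences
$$
N \wedge_\Lambda X \wedge_A X^\vee \to N \to N \wedge_\Lambda L \,.
$$
This proves~(a).

The composition map $F_A(X, Y) \wedge_\Lambda F_A(Z, X) \to F_A(Z, Y)$ is
an equivalence for $Z = X$, hence for all $Z$ in $\thk(X)$.  Taking $Z$ to
be free gives~(b).

Let $T$ be the exact functor that takes an $A$-module to a countably
infinite sum of copies of it.  Since $T(X) \simeq X$, it restricts to an
endofunctor of $\thk(X)$.  From $id \vee T \simeq T$ we get $id + E(T) =
E(T)$.  Hence $E(\Lambda) \simeq 0$, and~(c) follows from~(3.1).
\qed
\enddemo

\proclaim{Proposition 3.3}
Let $A$ be tame of type $(d,e)$, with $w = d+e \ge 1$, and let $X$ have all
four properties in Lemma~2.4.  Then $\Lambda$ is connective and $L$ is tame
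of type $(w-1, 0)$.
\endproclaim

\demo{Proof}
By properties~(a) and~(b) of~$X$, the $S$-algebra $\Lambda$ is connective
and the left $A$-module $X^\vee$ is $(-d)$-connective.  Since $X$ is
connective and $A$ is tame, $X \wedge_A X^\vee$ is $(-w)$-connective.  The
cofiber sequence in Lemma~3.2(a) shows that $L$ is $(1-w)$-connective.

Let $M$ and $N$ be connective right and left $L$-modules.  Since $L
\wedge_\Lambda L \simeq L$, we have
$$
M \wedge_L N \simeq M \wedge_\Lambda N \,.
$$
The right hand side is connective, because $\Lambda$ is connective.
\qed
\enddemo

\head 4. Nilpotent extensions \endhead

We keep the hypotheses of Proposition~3.3, and consider a map $f \: A \to
B$ with fiber~$I$.  The $B$-module $X' = X \wedge_A B$ inherits
properties~(c) and~(d) of Lemma~2.4.  Let $\Lambda'$ and $L'$ be the
$S$-algebras associated to $B$ and $X'$ as in Section~3.  Base change
along~$f$ gives a map of exact sequences
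$$
\CD
\Perf(A) @>>> \Perf(\Lambda) @>>> \Perf(L) \\
@VVV @VVV @VVV \\
\Perf(B) @>>> \Perf(\Lambda') @>>> \Perf(L') \,,
\endCD
\tag 4.1
$$
whose right hand square is induced by a commutative square of $S$-algebras.
Lemma~3.2 applies to both rows.

To identify the fiber of $L \to L'$, we associate to each $A$-bimodule $Q$
the $\Lambda$-bimodule and the $L$-$\Lambda$-bimodule
$$
Q^\sharp = F_A(X, X \wedge_A Q) \qquad\text{and}\qquad
Q^+ = L \wedge_\Lambda Q^\sharp \,.
$$
These constructions are exact in~$Q$.  We have $A^\sharp = \Lambda$,
$B^\sharp \simeq \Lambda'$ and $A^+ = L$.  By Lemma~3.2(b), evaluation is a
natural equivalence of $\Lambda$-$A$-bimodules
$$
Q^\sharp \wedge_\Lambda X \simeq X \wedge_A Q \,.
\tag 4.2
$$
By Lemma~3.2(a), the $L$-bimodules form a full subcategory of the
$L$-$\Lambda$-bimodules.

\proclaim{Lemma 4.3}
(a) $Q^+$ is an $L$-bimodule.

(b) If $Q$ is $n$-positive over~$A$, then $Q^+$ is $n$-positive over~$L$.

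(c) The map $I^+ \to L$ exhibits $I^+$ as the fiber of $L \to L'$.
\endproclaim

\demo{Proof}
Since $L \wedge_\Lambda X \simeq 0$, the equivalence~(4.2) gives
$$
Q^+ \wedge_\Lambda X \simeq L \wedge_\Lambda X \wedge_A Q \simeq 0 \,.
$$
This proves~(a), by Lemma~3.2(a).

If $Q$ is $n$-positive, then $X \wedge_A Q$ is $n$-connective, and so is
$Q^\sharp$ by Lemma~2.4(b).  For a connective right $L$-module~$M$, the
module $M \wedge_L Q^+ \simeq M \wedge_\Lambda Q^\sharp$ is then
$n$-connective, since $\Lambda$ is connective.  This proves~(b).

For~(c) we must show that the canonical map $B^+ \simeq L \wedge_\Lambda
\Lambda' \to L'$ is an equivalence.  We have
$$
(L \wedge_\Lambda \Lambda') \wedge_{\Lambda'} X'
\simeq L \wedge_\Lambda X \wedge_A B \simeq 0 \,,
$$
so $L \wedge_\Lambda \Lambda'$ is a right $L'$-module, by Lemma~3.2(a)
for~$B$.  Hence the first map in the factorization
$$
L \wedge_\Lambda \Lambda' \to L \wedge_\Lambda L' \to L'
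$$
is an equivalence.  The second map is an equivalence because $L'$ is a left
$L$-module and $L \wedge_\Lambda L \simeq L$.
\qed
\enddemo

\proclaim{Proposition 4.4}
If $A \to B$ is a nilpotent extension, then so is $L \to L'$.
\endproclaim

\demo{Proof}
The fiber $I^+$ is positive by Lemma~4.3.  Choose a factorization $I^r \to
Q \to A$ with $Q$ a $1$-positive bimodule.  Put $J = I^\sharp$, and let
$J^r \to \Lambda$ be the $r$-th smash power over $\Lambda$ of the map $J
\to \Lambda$.

By naturality, the equivalence $J \wedge_\Lambda X \simeq X \wedge_A I$
from~(4.2) commutes with the two maps to~$X$.  Applying it $r$ times, we
get an equivalence
$$
J^r \wedge_\Lambda X \simeq X \wedge_A I^r
$$
of $\Lambda$-$A$-bimodules over~$X$.  Thus $J^r \wedge_\Lambda X \to X$
factors through $X \wedge_A Q$.  By adjunction, $J^r \to \Lambda$ factors
through $Q^\sharp$ as a map of $\Lambda$-bimodules.  Therefore $L
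\wedge_\Lambda J^r \to L$ factors through~$Q^+$.

For every right $L$-module $M$ we have $M \wedge_L I^+ \simeq M
\wedge_\Lambda J$, naturally and over~$M$.  By induction, the $r$-th smash
power of $I^+ \to L$, formed over~$L$, is the map $L \wedge_\Lambda J^r \to
L$.  We have factored this map through $Q^+$ in $L$-$\Lambda$-bimodules,
hence also in the full subcategory of $L$-bimodules.  Finally, $Q^+$ is
$1$-positive by Lemma~4.3(b).
\qed
\enddemo

\head 5. Truncating invariants \endhead

We can now iterate the construction.

\proclaim{Theorem 5.1}
Let $A$ be tame of type $(d,e)$, with $w = d+e \ge 1$.  There is a
connective $S$-algebra~$R$, with one object, such that $E(A) \simeq
\Sigma^{-w} E(R)$ for every localizing invariant~$E$.

For each nilpotent extension $f \: A \to B$ there is a map $g \: R \to R'$
of connective $S$-algebras, surjective on $\pi_0$ with nilpotent kernel,
such that
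$$
E(f) \simeq \Sigma^{-w} E(g) \,,
$$
naturally in~$E$.  If the fiber of $f$ is $n$-positive, then the fiber of
$g$ is $n$-connective.
\endproclaim

\demo{Proof}
Put $f_0 = f$, and let $f_i \: A_i \to B_i$ be the map $L \to L'$
associated to~$f_{i-1}$, for $1 \le i \le w$.  The source $A_i$ does not
depend on~$f$.  It has one object, and is tame of type $(w-i, 0)$ by
Proposition~3.3.  Each $f_i$ is a nilpotent extension by Proposition~4.4,
and if the fiber of $f_{i-1}$ is $n$-positive then so is that of $f_i$, by
Lemma~4.3.  By Lemma~3.2(c) and diagram~(4.1) we have $E(f_i) \simeq \Sigma
E(f_{i-1})$.

The $S$-algebra $R = A_w$ is connective, so $g = f_w$ has the stated
properties by Lemma~2.3(a).
\qed
\enddemo

\proclaim{Theorem 5.2}
Let $A$ be tame and let $f \: A \to B$ be a nilpotent extension.  Then
$E(f)$ is an equivalence for every truncating invariant~$E$.  In
particular, the square~$(1.1)$ is homotopy cartesian.
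\endproclaim

\demo{Proof}
After increasing $d$ if necessary, we may apply Theorem~5.1.  Since $E$ is
truncating, $E(g) \simeq E(\pi_0 g)$.  A truncating invariant takes every
surjection of discrete rings with nilpotent kernel to an equivalence
\cite{LT19, 3.5}, so $E(g)$ is an equivalence.  The last assertion is the
case $E = K^{inv}$, which is truncating by \cite{DGM13, 7.0.0.2}.
\qed
\enddemo

Write $K(A,B)$ for the fiber of $K(A) \to K(B)$, and similarly for the
cyclic homology of $\Q$-algebras.

\proclaim{Corollary 5.3}
Let $A \to B$ be a nilpotent extension with fiber~$I$, where $A$ is tame of
type $(d,e)$ and $w = d+e \ge 1$.

(a) There is an isomorphism $K_*(A,B) \otimes \Q \cong HC_{*-1}(A_{\Q},
B_{\Q})$.

(b) If $I$ is $n$-positive, with $n\ge1$, then $K(A,B)$ is
$(n+1-w)$-connective.
\endproclaim

\demo{Proof}
By Theorem~5.1 it suffices to treat $R \to R'$, with $w$ replaced by~$0$.
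Then~(a) is Goodwillie's theorem \cite{Go86}, in the form given in
\cite{LT19, \S3}, and~(b) is Waldhausen's connectivity estimate, see
\cite{Le22, 3.3}.
\qed
\enddemo

\remark{Remark 5.4}
If $f$ is a map of algebras over a connective commutative $S$-algebra~$k$,
then all of our categories and functors are $k$-linear.  The theorems
therefore also hold for invariants of $k$-linear categories.  Examples of
truncating invariants of this kind are homotopy $K$-theory over~$\Z$, and
periodic cyclic homology over a field of characteristic zero \cite{LT19,
\S3}.
\endremark

\head 6. Approximable categories \endhead

Consider a presentable stable $\infty$-category with a compact generator,
and identify it with the category of right modules over the endomorphism
$S$-algebra~$A$ of that generator.  In homological indexing, Neeman's
definition \cite{Ne18} reads as follows.  The category is {\it weakly
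approximable\/} if, for some choice of generator, there are a $t$-structure
with connective part $\cT_{\ge0}$ and an integer $a\ge1$ such that

(i) $\Sigma^a A$ lies in $\cT_{\ge0}$, and every object of $\cT_{\ge0}$ is
$(-a)$-connective as a spectrum;

(ii) every $M$ in $\cT_{\ge0}$ sits in a cofiber sequence $C \to M \to M'$,
with $M'$ in $\cT_{\ge1}$ and $C$ in the closure of $\{\Sigma^j A \mid -a
\le j \le a\}$ under sums, extensions and retracts.

\proclaim{Proposition 6.1}
In this situation, $A$ is tame of type $(2a, 2a)$.
\endproclaim

\demo{Proof}
By~(i), $A$ is $(-2a)$-connective.  Let $M$ be a right $A$-module that is
connective as a spectrum, and write $t_{\ge m} M$ for its covers in the
given $t$-structure.  We first show that $M$ lies in $\cT_{\ge-a}$.

For $m<-a$, condition~(ii) gives a cofiber sequence $C \to t_{\ge m} M \to
M'$, with $M'$ in $\cT_{\ge m+1}$ and $C$ in the closure of the $\Sigma^j
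A$ with $j<0$ under sums, extensions and retracts.  Every map $C \to M$ is
null, so $t_{\ge m} M \to M$ factors through~$M'$.  By the universal
property of the cover, $t_{\ge m} M$ is a retract of~$M'$, and thus lies in
$\cT_{\ge m+1}$.  Hence $t_{\ge -a} M \simeq t_{\ge m} M$ for all $m \le
-a$.  By~(i), the map $t_{\ge m} M \to M$ is an isomorphism on $\pi_j$ when
$m \le j-a$.  It follows that $t_{\ge -a} M \simeq M$.

Repeated use of~(ii) now gives a sequence $M = M_0 \to M_1 \to \dots$ with
$M_i$ in $\cT_{\ge i-a}$, such that the fiber of each map $M \to M_i$ is
built from the $\Sigma^j A$ with $j \ge -2a$.  The colimit of the $M_i$ is
zero by~(i), so $M$ is the colimit of these fibers.  Hence $M \wedge_A N$
is $(-2a)$-connective for every connective left module~$N$.
\qed
\enddemo

\proclaim{Proposition 6.2}
Let $\cE$ be a small exact category in which $\operatorname{Ext}^i$
vanishes for $i>d$.  Let $A$ be the full spectral subcategory of $D^b(\cE)$
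on the objects of~$\cE$.  Then $A$ is tame of type $(d,0)$, and $\Perf(A)$
is the idempotent completion of $D^b(\cE)$.
\endproclaim

\demo{Proof}
Only the condition on smash products needs proof.  Let $M$ and $N$ be
connective.  Since $M$ is a filtered colimit of objects of $D^b(\cE)$, each
class in $\pi_*(M \wedge_A N)$ comes from $C \wedge_A N$, for some map $C
\to M$ from a bounded chain complex.  Consider the brutal truncation
sequence $C_{<0} \to C \to C_{\ge0}$.  The restriction of $C \to M$ to
$C_{<0}$ is null, because $M$ is connective.  Hence the class also comes
from $C_{\ge0} \wedge_A N$, which is connective.
\qed
\enddemo

\remark{Remark 6.3}
Every $(-1)$-connective $S$-algebra is tame of type $(1,0)$, by \cite{Le22,
3.1}.  Theorem~5.2 and Lemma~2.3(b) therefore contain \cite{Le22,
Theorem~C}, without its finite generation hypothesis.
\endremark

\head 7. Quotient stacks \endhead

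Let $\cX$ be a quasi-compact derived algebraic stack with affine diagonal.
Let $D(\cX)$ be its category of quasi-coherent complexes, with the standard
$t$-structure, and let $\Gamma$ denote derived global sections.  We
consider two conditions, where $d\ge1$.

(i) $H^j(\cX; F) = 0$ for all $j>d$ and all quasi-coherent sheaves~$F$.

(ii) Every connective object of $D(\cX)$ receives a map from a sum of
vector bundles that is surjective on~$\pi_0$.

\proclaim{Lemma 7.1}
Let $G$ be a reductive group over a field of characteristic zero, acting on
a quasi-compact open subscheme $Z$ of an affine derived scheme.  Then $\cX
= [Z/G]$ satisfies~(i) for some~$d$, and~(ii).
\endproclaim

\demo{Proof}
Taking $G$-invariants is exact, and $Z$ is separated and has a finite
affine cover.  This gives~(i).  Let $F$ be connective.  The scheme $Z$ is
covered by affine open sets $Z_s$, where $s \in \pi_0 \Gamma(Z, \cO_Z)$,
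and $\pi_0 \Gamma(Z_s, F) = \pi_0 \Gamma(Z, F)[s^{-1}]$.  Hence $\pi_0
\Gamma(Z, F)$ generates the sheaf $\pi_0 F$.  This representation of $G$ is
a sum of finite-dimensional ones, and it maps equivariantly to $\Gamma(Z,
F)$ by semisimplicity.  This gives~(ii).
\qed
\enddemo

By theorems of Totaro \cite{To04} and Gross \cite{Gr17}, every
quasi-compact and quasi-separated classical stack with affine stabilizers
and the resolution property is the quotient of a quasi-affine scheme by
some~$GL_n$.  By \cite{Th87} this applies to the quotient of a
quasi-projective scheme by a linearized action of any linear algebraic
group.

\proclaim{Theorem 7.2}
Suppose that $\cX$ satisfies~(i) and~(ii).  Then $\Perf(\cX) \simeq
\Perf(A)$ for an $S$-algebra $A$ that is tame of type $(d,0)$.

Let $i \: \cY \to \cX$ be a closed immersion such that $\pi_0 \cO_{\cX} \to
\pi_0 i_* \cO_{\cY}$ has nilpotent kernel.  Then
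$$
i^* \: E(\Perf(\cX)) \to E(\Perf(\cY))
$$
is an equivalence for every truncating invariant~$E$.  In particular, the
relative $K$-theory of $i$ agrees with its relative topological cyclic
homology.
\endproclaim

\demo{Proof}
By~(i) and the convergence of Postnikov towers in $D(\cX)$, the functor
$\Gamma$ takes connective objects to $(-d)$-connective spectra.  It
preserves sums that are uniformly bounded above, by the \v Cech complex of
an affine cover, and therefore it preserves all sums.  So perfect complexes
are compact.  By repeated use of~(ii), every connective object of $D(\cX)$
is built from the $\Sigma^j P$, with $P$ a vector bundle and $j\ge0$.

Suppose that $\Gamma(F \otimes P)$ is connective for all vector
bundles~$P$.  It follows that
$$
\Gamma(F \otimes F') \text{ is connective for all connective } F' \,.
\tag 7.3
$$
Take $F' = q_* \cO_U$, where $q \: U \to \cX$ is a smooth surjection from
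an affine derived scheme.  The map $q$ is affine, so $F'$ is connective and
$\Gamma(F \otimes F') \simeq \Gamma(U, q^* F)$.  We conclude that $F$ is
connective.  Applied to all shifts of~$F$, this also shows that the vector
bundles generate $D(\cX)$.

Let $A$ be the full spectral subcategory on a set of representatives for
the vector bundles.  It is $(-d)$-connective, and $\Perf(A) \simeq
\Perf(\cX)$.  The functors
$$
F \mapsto \Gamma(F \otimes (-)^\vee) \qquad\text{and}\qquad
F' \mapsto \Gamma((-) \otimes F')
$$
identify $D(\cX)$ with the right and the left $A$-modules, respectively.
The smash product of these two modules over $A$ is $\Gamma(F \otimes F')$,
since both expressions preserve colimits in $F$ and agree on vector
bundles.  By~(7.3), every connective object of $D(\cX)$ defines a positive
left module.  We have also seen that every connective left module comes
from a connective object.  Hence $A$ is tame of type $(d,0)$.

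Let $B$ have the same objects as~$A$, with the mapping spectra of the
bundles $i^* P$ on~$\cY$.  Since $i_*$ is conservative and preserves
colimits, these bundles are compact generators of $D(\cY)$, and $\Perf(B)
\simeq \Perf(\cY)$.  The action of $D(\cX)$ on itself defines an exact
monoidal functor from $D(\cX)$ to $A$-bimodules.  By~(7.3) it takes
$n$-connective objects to $n$-positive bimodules.  It takes the fiber $\cI$
of $\cO_{\cX} \to i_* \cO_{\cY}$ to the fiber of $A \to B$.  Now $\cI$ is
connective, and for large $r$ the map $\cI^{\otimes r} \to \cO_{\cX}$ is
zero on~$\pi_0$, so that it lifts to $\tau_{\ge1} \cO_{\cX}$.  Thus $A \to
B$ is a nilpotent extension, and Theorem~5.2 applies.
\qed
\enddemo

\remark{Remark 7.4}
We may take $\cY$ to be the classical truncation of~$\cX$, or its reduction
when $\cX$ is noetherian.  For the Postnikov truncation $\cY = \tau_{\le n}
\cX$ the fiber $\cI$ is $(n+1)$-connective, so Corollary~5.3(b) shows that
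$K(\cX) \to K(\tau_{\le n} \cX)$ has $(n+2-d)$-connective fiber.
\endremark

\head 8. Homotopy fixed points \endhead

Let $G = \Z^n$.  We call a spectrum $N$ with $G$-action {\it unipotent\/}
if, for each standard generator $g$ of~$G$, every class in $\pi_*(N)$ is
annihilated by a power of $g-1$.  This property is preserved by shifts,
cofibers and sums.  For unipotent~$N$ we have the implication
$$
\pi_j(N^{hG}) = 0 \quad\Longrightarrow\quad \pi_j(N) = 0 \,.
\tag 8.1
$$
For $n=1$ this holds because $\pi_j(N^{h\Z})$ surjects onto the invariants
of $\pi_j(N)$, which are nonzero when $\pi_j(N)$ is nonzero.  The general
case follows by induction, since $N^{h\Z}$ is unipotent for the remaining
action of $\Z^{n-1}$.

\proclaim{Theorem 8.2}
Let $R$ be a connective $S$-algebra with one object and a unipotent
$G$-action.  Then $R^{hG}$ is tame of type $(n,0)$.

If $R \to R'$ is an equivariant nilpotent extension, with $R'$ also
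unipotent, then $E(R^{hG}) \to E((R')^{hG})$ is an equivalence for every
truncating invariant~$E$.
\endproclaim

\demo{Proof}
Put $A = R^{hG}$.  Since $BG$ is an $n$-torus, $A$ is $(-n)$-connective and
the functor $(-)^{hG}$ preserves colimits.  On left $R$-modules with a
compatible $G$-action this functor is corepresented by~$R$.

Let $N$ be such a module, connective and unipotent.  By attaching cells we
obtain a cofiber sequence $N' \to N \to N''$, where $N'$ is built from the
$\Sigma^j R$ with $j\ge0$, and $\pi_j((N'')^{hG}) = 0$ for all $j\ge0$.
Then $N''$ is connective and unipotent, so it is zero by~(8.1).  Hence
$N^{hG}$ is built from the $\Sigma^j A$ with $j\ge0$, and is therefore
positive.

Any left $A$-module $N_0$ is equivalent to $N^{hG}$, for the unipotent
module $N = R \wedge_A N_0$.  If $N_0$ is connective then so is~$N$,
by~(8.1), and $N_0$ is positive.  Thus $A$ is tame of type $(n,0)$.

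Let $J$ be the fiber of $R \to R'$.  It is connective and unipotent, so $I
= J^{hG}$ is positive.  For large $r$ the smash power $J^r \to R$ lifts to
$\tau_{\ge1} R$ as an equivariant bimodule map.  We get a factorization
$$
I^r \to (J^r)^{hG} \to (\tau_{\ge1} R)^{hG} \to A \,,
$$
in which $(\tau_{\ge1} R)^{hG}$ is $1$-positive.  Now apply Theorem~5.2.
\qed
\enddemo

\head 9. A counterexample \endhead

We finish by showing that a lower bound on the homotopy groups of $A$ is
not enough, however highly connected the map is.

\proclaim{Proposition 9.1}
Let $k$ be a field and let $m \in \{1,2\}$.  There is a differential graded
$k$-algebra~$A$, with homotopy concentrated in degrees $0$ and $-m-1$, that
has the following property.  For each $n\ge1$ there is a nilpotent
extension $f \: A \to B$ with fiber $\Sigma^{2mn} A$, such that $E(B)
\simeq E(k)$ for every truncating invariant~$E$, and such that $E(f)$ is
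null if $m=2$ and is divisible by~$2$ if $m=1$.

In particular, the square~$(1.1)$ is not homotopy cartesian when $k =
\F_2$.
\endproclaim

\demo{Proof}
Let $P = k[t]$, with $|t| = m$ and zero differential, and let $C$ be the
mapping cone of $t \: \Sigma^m P \to P$.  Let $A$ be the endomorphism
algebra of~$C$.  Since $C \simeq k$, it has the stated homotopy groups.  It
is an algebra over $k[t^2]$, and is free as a graded module.

Put $P' = P/(t^{2n})$ and $B = A/t^{2n}A$.  The fiber of $f \: A \to B$ is
the bimodule $\Sigma^{2mn} A$.  It is $1$-positive, so $f$ is a nilpotent
extension.  Moreover, $B$ is the endomorphism algebra of the $P'$-module $C
\otimes_P P'$.  The cone of $t^{2n} = 0$ on $P'$ is an iterated extension
of shifts of this module, and contains $P'$ as a summand.  Hence $\Perf(B)
\simeq \Perf(P')$, and $E(B) \simeq E(P') \simeq E(k)$.

Under these equivalences, $E(f)$ is induced by the functor $M \mapsto M
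\otimes_P k$ from $\thk(C)$ to $\Perf(k)$.  Every object of $\thk(C)$ is
perfect over~$k$, so there is also a forgetful functor $U \: \thk(C) \to
\Perf(k)$.  The natural cofiber sequence
$$
\Sigma^m U(M) @>t>> U(M) \to M \otimes_P k
$$
and additivity give $E(f) = (1 - (-1)^m) E(U)$.

Finally, $\pi_{-2} K^{inv}(\F_2) \cong \pi_{-1} TC(\F_2) \cong \Z_2$ by
\cite{HM97}.  A map that is divisible by~$2$ cannot be surjective onto this
group.
\qed
\enddemo

\Refs
\widestnumber\key{DGM13}

\ref \key BGT13 \by A. J. Blumberg, D. Gepner and G. Tabuada
\paper A universal characterization of higher algebraic $K$-theory
\jour Geom. Topol. \vol 17 \yr 2013 \endref

\ref \key Bo10 \by M. V. Bondarko
\paper Weight structures vs. $t$-structures; weight filtrations, spectral
sequences, and complexes (for motives and in general)
\jour J. $K$-Theory \vol 6 \yr 2010 \endref

\ref \key BV20 \by M. V. Bondarko and S. V. Vostokov
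\paper On weakly negative subcategories, weight structures, and (weakly)
approximable triangulated categories
\jour Lobachevskii J. Math. \vol 41 \yr 2020 \endref

\ref \key DGM13 \by B. I. Dundas, T. G. Goodwillie and R. McCarthy
\book The local structure of algebraic $K$-theory
\publ Springer \yr 2013 \endref

\ref \key ES22 \by E. Elmanto and V. Sosnilo
\paper On nilpotent extensions of $\infty$-categories and the cyclotomic
trace \jour Int. Math. Res. Not. \yr 2022 \endref

\ref \key Go86 \by T. G. Goodwillie
\paper Relative algebraic $K$-theory and cyclic homology
\jour Ann. of Math. \vol 124 \yr 1986 \endref

\ref \key Gr17 \by P. Gross
\paper Tensor generators on schemes and stacks
\jour Algebr. Geom. \vol 4 \yr 2017 \endref

\ref \key HNS24 \by Y. Harpaz, T. Nikolaus and V. Saunier
\paper Trace methods for stable categories I: The linear approximation of
algebraic $K$-theory \paperinfo arXiv:2411.04743 \endref

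\ref \key HM97 \by L. Hesselholt and I. Madsen
\paper On the $K$-theory of finite algebras over Witt vectors of perfect
fields \jour Topology \vol 36 \yr 1997 \endref

\ref \key LT19 \by M. Land and G. Tamme
\paper On the $K$-theory of pullbacks
\jour Ann. of Math. \vol 190 \yr 2019 \endref

\ref \key Le22 \by I. Levy
\paper The algebraic $K$-theory of the $K(1)$-local sphere via $TC$
\paperinfo arXiv:2209.05314 \endref

\ref \key Ne92 \by A. Neeman
\paper The connection between the $K$-theory localization theorem of
Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and
Ravenel \jour Ann. Sci. \'Ecole Norm. Sup. \vol 25 \yr 1992 \endref

\ref \key Ne18 \by A. Neeman
\paper Triangulated categories with a single compact generator and a Brown
representability theorem \paperinfo arXiv:1804.02240 \endref

\ref \key Pa12 \by D. Pauksztello
\paper A note on compactly generated co-$t$-structures
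\jour Comm. Algebra \vol 40 \yr 2012 \endref

\ref \key Sc04 \by M. Schlichting
\paper Delooping the $K$-theory of exact categories
\jour Topology \vol 43 \yr 2004 \endref

\ref \key SS03 \by S. Schwede and B. Shipley
\paper Stable model categories are categories of modules
\jour Topology \vol 42 \yr 2003 \endref

\ref \key Th87 \by R. W. Thomason
\paper Equivariant resolution, linearization, and Hilbert's fourteenth
problem over arbitrary base schemes
\jour Adv. Math. \vol 65 \yr 1987 \endref

\ref \key To04 \by B. Totaro
\paper The resolution property for schemes and stacks
\jour J. Reine Angew. Math. \vol 577 \yr 2004 \endref

\ref \key Wag72 \by J. B. Wagoner
\paper Delooping classifying spaces in algebraic $K$-theory
\jour Topology \vol 11 \yr 1972 \endref

\endRefs

\enddocument
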